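\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Diagonal Ramsey via two weighted books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that
\[R(k,k)\le 3.15^k\]
for all sufficiently large $k$, improving the previous bound of $3.4451^k$. The proof grows a red book and a blue book from one reservoir of vertices. Every step reweights both page sets, and a correlation inequality for two positive semidefinite kernels shows that some step loses little. The numerical work can be checked with a pocket calculator.
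\end{abstract}
\maketitle

\section{Introduction}
Let $R(k,\ell)$ be the least $N$ for which every red--blue coloring of the edges of $K_N$ has a red $K_k$ or a blue $K_\ell$. Erd\H{o}s and Szekeres \cite{ES} proved in 1935 that
\begin{equation}\label{eq:ES}
R(k+1,\ell+1)\le\binom{k+\ell}{k}.
\end{equation}
The quasirandomness method of Thomason \cite{Tho} and Conlon \cite{Con} gave subexponential savings. It culminated in the bound $R(k+1,k+1)\le e^{-c(\log k)^2}\binom{2k}{k}$ of Sah \cite{Sah}.

Campos, Griffiths, Morris and Sahasrabudhe \cite{CGMS} were the first to bring the base of the exponential below $4$. Gupta, Ndiaye, Norin and Wei \cite{GNNW} lowered it to $3.7992\ldots$, and Lu and Wang \cite{LW} to $3.69507$. Next came the value $3.4986238$ of Zhao, Booth-Clibborn and Schwahn, and the announced values $3.4913\ldots$ (EvolvingPrograms) and $3.4826\ldots$ (Quantavane). We know these three only through the account in \cite{CFW}. The best earlier base known to us is $3.4451$, from a computer-assisted proof of Chen, Fan and Wang \cite{CFW}.

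\begin{theorem}\label{thm:main}
We have $R(k,k)=O(e^{1.1474k})$. In particular, $R(k,k)\le 3.15^k$ for all sufficiently large $k$.
\end{theorem}

The method also improves \eqref{eq:ES} for every ratio $\ell/k$.

\begin{theorem}\label{thm:off}
Uniformly for $1\le\ell\le k$,
\[R(k,\ell)\le\Big(\frac45\Big)^{\ell}e^{o(k)}\binom{k+\ell}{\ell}.\]
\end{theorem}

The corresponding uniform factor in \cite{GNNW} is $e^{-\ell/20}$. The finer, ratio-dependent estimate of that paper remains stronger when $\ell/k$ is small.

\subsection{The Ramsey problem}
A red \emph{book} consists of a red clique, its \emph{spine}, and a \emph{page set} joined to the whole spine in red. If the spine has $i$ vertices and the page set has at least $R(k-i,\ell)$, there is a red $K_k$ or a blue $K_\ell$. The algorithm of \cite{CGMS} chooses spine vertices from a reservoir $X$ while keeping the red density between $X$ and the page set high. The arguments of \cite{GNNW,LW,CFW} use one page set in the same way. Balister, Bollob\'as, Campos, Griffiths, Hurley, Morris, Sahasrabudhe and Tiba \cite{BBC} instead keep one page set for each color. This symmetric arrangement is economical, but their algorithm loses a large constant factor in $X$ at each step.

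We use the symmetric arrangement and make that loss small. Suppose that $x\in X$ joins the red spine. The red page set is then cut down to the red neighbors of $x$. We also \emph{tilt} the blue page set slightly towards the blue neighbors of $x$, at a small cost in entropy. The effects on the two densities at a vertex $x'\in X$ are described by positive semidefinite kernels $u(x,x')$ and $v(x,x')$. In effect, $x'$ receives weight $e^{u+\beta v}$ in a red step and $e^{\alpha u+v}$ in a blue step, where $\alpha,\beta$ are the strengths of the tilts. Our central estimate says that for $\alpha=\beta=1/3$ the \emph{smaller} of these two weights has mean at least $1/1.1635$, up to negligible errors. So the coloring inside $X$ can do little harm.

Several ingredients come from earlier work. The use of one page set per color, and of the positivity of mixed moments of such kernels, is from \cite{BBC}. A score containing a high power of the excess density, and the feeding of linear bounds on $\log R(k,\ell)$ back into the argument, are from \cite{GNNW}. Unequal exponents on the set sizes appear in \cite{LW}. In the one-page setting, \cite{CFW} exploits a reweighting of the page set after a step of the other color. What is new here is the correlation inequality of Section~\ref{sec:kernels} and the two-book theorem that it yields, Theorem~\ref{thm:book}.

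\subsection{Other Ramsey results}
The lower bound $R(k,k)\ge 2^{k/2+o(k)}$ of Erd\H{o}s \cite{Erd} is still far from Theorem~\ref{thm:main}. For progress on lower bounds off the diagonal, see Ma, Shen and Xie \cite{MSX} and Brada\v{c} \cite{Bra}. We treat two colors only, and refer to \cite{BBC} for more colors.

\subsection{Notation}
Logarithms are natural, and $0\log0=0$. The letter $c\in\{R,B\}$ denotes a color, and $N_c(x)$ is the neighborhood of $x$ in that color. For $d\in(0,1]$ and $s\in[0,1]$ put
\[I(d,s)=d\,F(1-s+s/d)+(1-d)F(1-s),\qquad F(t)=t\log t.\]
This is the relative entropy of Bernoulli$(d+s(1-d))$ with respect to Bernoulli$(d)$. Since $F$ is convex, $I$ is convex and nonincreasing in $d$, and $I(d,s)\le I(d,1)=\log(1/d)$.

\subsection{Outline}
Section~\ref{sec:kernels} contains the correlation inequality and Section~\ref{sec:books} the book theorem. Section~\ref{sec:ramsey} converts the latter into Theorems~\ref{thm:main} and~\ref{thm:off}.

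\section{Positive semidefinite kernels}\label{sec:kernels}

\begin{definition}
A \emph{certificate} is a tuple $(\alpha,\beta,\lambda_R,\lambda_B)$ with $\alpha,\beta\in(0,1]$ and $\lambda_R,\lambda_B>0$ for which some function
\[\Pi(u,v)=1+c_1u+c_2v+c_3(e^{\alpha u}-1)(e^{\beta v}-1),\qquad c_1,c_2,c_3\ge0,\]
satisfies
\begin{equation}\label{eq:cert}
\Pi(u,v)\le\min\big(\lambda_Re^{u+\beta v},\ \lambda_Be^{\alpha u+v}\big)\qquad\text{for all }u,v\in\mathbb R.
\end{equation}
We also require that $c_3=0$ or $\alpha+\beta<1$.
\end{definition}

Finding a certificate reduces to a problem in one variable.

\begin{lemma}\label{lem:onevar}
Let $n\ge3$ be an integer, and let $\gamma_1,\gamma_2,\gamma_3,\Lambda,U_0>0$ with $\gamma_3/\Lambda<n^n/(n-1)^{n-1}$. Suppose that
\begin{equation}\label{eq:poly}
\Lambda U^n(\gamma_3U+n\gamma_2-\gamma_1)-\gamma_3\big(\gamma_3U^2-(\gamma_3+\gamma_1-\gamma_2)U+\gamma_1\big)=(U-U_0)Q(U)
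\end{equation}
for a polynomial $Q$ that is positive on $(0,\infty)$. Put
\[G(U)=\Lambda U^n-\gamma_3(U-1),\qquad H(U)=\gamma_2\Big(1+\log\frac{G(U)}{\gamma_2}\Big)-\gamma_1\log U+\gamma_3(U-1).\]
Then for all $U,V>0$,
\[\Lambda U^nV\ge H(U_0)+\gamma_1\log U+\gamma_2\log V+\gamma_3(U-1)(V-1).\]
\end{lemma}
\begin{proof}
The bound on $\gamma_3/\Lambda$ makes $G$ positive on $(0,\infty)$. The quantity that we must show to be at least $H(U_0)$ is
\[G(U)V-\gamma_2\log V-\gamma_1\log U+\gamma_3(U-1).\]
Its minimum over $V$, attained at $V=\gamma_2/G(U)$, is $H(U)$. Differentiation shows that $UG(U)H'(U)$ is the left side of \eqref{eq:poly}. Hence $H$ is smallest at $U_0$.
\end{proof}

\begin{proposition}\label{prop:certs}
The following are certificates:
\[\mathsf C_0=(1,1,1,1),\qquad\mathsf C_1=(\tfrac13,\tfrac13,1.1635,1.1635),\qquad\mathsf C_2=(\tfrac14,\tfrac14,1.698,1.1163).\]
\end{proposition}
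\begin{proof}
For $\mathsf C_0$ take $\Pi=1+u+v$. For the others we apply Lemma~\ref{lem:onevar} three times. In each case $\Lambda$ is the rational number that makes the left side of \eqref{eq:poly} vanish at $U_0$.
\begin{center}\small
\begin{tabular}{cccccl}
\toprule
$n$&$(\gamma_1,\gamma_2,\gamma_3)$&$U_0$&$\Lambda$&$H(U_0)$&$q(U)$\\
\midrule
3&$(5,5,17)$&0.93&$3.18808\ldots$&$2.74025\ldots$&$54U^3+82U^2-213U+91$\\
4&$(21,35,100)$&0.71&$21.43647\ldots$&$12.63525\ldots$&$21U^4+40U^3+28U^2-80U+29$\\
4&$(35,21,100)$&1&$14.09395\ldots$&$12.62570\ldots$&$14U^4+21U^3+21U^2-79U+35$\\
\bottomrule
\end{tabular}
\end{center}
The condition on $\gamma_3/\Lambda$ holds in each line. The polynomial $q$ is obtained by rounding down the coefficients of $Q$ in the first line, and those of $Q/100$ in the other two. So it suffices to show that $q>0$ on $(0,\infty)$, where $q''\ge42$. At $t=0.75$, $0.55$ and $0.7$, respectively, we have $q(t)>0.15$ and $|q'(t)|<1.2$. Therefore $q\ge q(t)-q'(t)^2/84>0$.

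Use the first line with $(U,V)=(e^{u/3},e^{v/3})$ and with $(U,V)=(e^{v/3},e^{u/3})$. Dividing by $2.74025$ gives $\mathsf C_1$. Use the second line with $(U,V)=(e^{u/4},e^{v/4})$ and the third with $(U,V)=(e^{v/4},e^{u/4})$. Lowering both constant terms to $12.6257$ and dividing by this number gives $\mathsf C_2$.
\end{proof}

If $x,x'$ are independent and identically distributed, $u=\langle\xi(x),\xi(x')\rangle$ and $v=\langle\zeta(x),\zeta(x')\rangle$, then, as in \cite[Lemma~3.2]{BBC},
\begin{equation}\label{eq:moments}
\E\,u^iv^j=\big\|\E\,\xi(x)^{\otimes i}\otimes\zeta(x)^{\otimes j}\big\|^2\ge0\qquad(i,j\ge0).
\end{equation}
Thus $\E\,\Pi(u,v)\ge1$. We need a version of this that discards large values.

\begin{lemma}\label{lem:limit}
Let $(u_r,v_r)$ be a sequence of finitely supported random pairs whose mixed moments are all nonnegative. Suppose that for a constant $C$, a sequence $\mu_r\to1$ and all $s\ge0$,
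\[\PP(u_r\ge C+s),\ \PP(v_r\ge C+s)\le C\Big(1+\frac{s}{\mu_rr}\Big)^{-r}.\]
Let $\Pi$ come from a certificate, and let $\gamma<1$. Then for some $M$, along a subsequence,
\[\E\big[\Pi(u_r,v_r)\one_{|u_r|,|v_r|\le M}\big]>\gamma.\]
\end{lemma}
\begin{proof}
Write $u^\pm$ for positive and negative parts. Since $(1+t/r)^r$ increases with $r$ for $t\ge0$, each fixed moment of $u_r^+$ is bounded as $r\to\infty$. For odd $j$ we have $\E(u_r^-)^j\le\E(u_r^+)^j$. So each moment of $|u_r|$ is bounded, and likewise for $|v_r|$. Pass to a subsequence converging in distribution to $(u,v)$. All mixed moments converge, so those of $(u,v)$ are nonnegative.

Moreover $\PP(u>C+s)\le Ce^{-s}$ for $s\ge0$. Comparing odd moments again gives
\[\E\sinh(tu^-)\le\E\sinh(tu^+)<\infty\qquad(0<t<1).\]
Hence $\E e^{t|u|}<\infty$ for $t<1$, and the same holds for $v$. If $c_3\ne0$ then $\alpha+\beta<1$, so $e^{\alpha|u|+\beta|v|}$ is integrable by H\"older's inequality. We may therefore integrate the Taylor series of $\Pi$ term by term, obtaining $\E\,\Pi(u,v)\ge1$. Choose a large $M$, not an atom of $|u|$ or $|v|$, with $\E[\Pi(u,v)\one_{|u|,|v|\le M}]>\gamma$. Convergence in distribution finishes the proof.
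\end{proof}

\section{Two weighted books}\label{sec:books}
Fix $\kappa_R,\kappa_B\ge0$, real numbers $A_R,A_B$, and $p_R,p_B\in(0,1)$.

\begin{definition}
A \emph{configuration} in a colored complete graph is a tuple of vertex sets $(S_R,S_B,X,Y_R,Y_B)$. The sets $X,Y_R,Y_B$ are nonempty and may overlap. For each color $c$ we require that $S_c$ is a possibly empty clique of color $c$, that $X\cup Y_c\subseteq N_c(x)$ for all $x\in S_c$, and that
\[d_c:=\min_{x\in X}\frac{|N_c(x)\cap Y_c|}{|Y_c|}>p_c.\]
Put $g_c=d_c-p_c$. For a positive integer $r$, the \emph{$r$-score} of the configuration is
\[|X|\prod_{c}|Y_c|^{\kappa_c}g_c^{\,r}e^{A_c|S_c|}.\]
\end{definition}

\begin{theorem}\label{thm:book}
Let $(\alpha,\beta,\lambda_R,\lambda_B)$ be a certificate, and put
\begin{equation}\label{eq:sigma}
\sigma_R=p_R^{-\kappa_R}e^{\kappa_BI(p_B,\beta)-A_R},\qquad\sigma_B=p_B^{-\kappa_B}e^{\kappa_RI(p_R,\alpha)-A_B}.
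\end{equation}
If $\lambda_R\sigma_R+\lambda_B\sigma_B<1$, then there is an $r$ such that, in every coloring, every configuration of maximum $r$-score has $|X|<r$.
\end{theorem}

We argue by contradiction. For each $r$, fix a coloring and a configuration of maximum $r$-score with $|X|\ge r$. Until the end of the proof, asymptotic notation refers to $r\to\infty$, and we pass to subsequences freely. The symbols $\PP_X$ and $\E_X$ refer to a uniform vertex of $X$. Functions on $Y_c$ are averaged uniformly.

\subsection{Consequences of maximality}
A \emph{weight} on $Y_c$ is a function $w\colon Y_c\to[0,\infty)$, one for each $r$, that is $O(1)$, takes $O(1)$ distinct values, and has mean $1+o(1)$. Define
\[f_c(x,y)=\one_{y\in N_c(x)}-d_c,\qquad h_w(x)=\frac r{g_c}\E_y\,w(y)f_c(x,y),\qquad\Ent(w)=\E\,w\log w.\]
Note that $\E_yf_c(x,y)\ge0$ for every $x\in X$.

\begin{lemma}\label{lem:tail}
Let $w_R,w_B$ be weights on $Y_R,Y_B$, each with at most $m$ nonzero values. Let $X',T_R,T_B\subseteq X$. Suppose that each $T_c$ is a clique of color $c$, joined in that color to all of $X'$ and to the support of $w_c$. Then for fixed real $s_R,s_B$,
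\begin{equation}\label{eq:joint}
\PP_X\big(x\in X',\,h_{w_R}\ge s_R,\,h_{w_B}\ge s_B\big)\le(1+o(1))m^{2+\kappa_R+\kappa_B}\prod_ce^{\kappa_c\Ent(w_c)-A_c|T_c|-s_c}.
\end{equation}
Also, if $w$ is a weight on $Y_c$ with mean $\mu$ and at most $m$ nonzero values, then for all $s\ge0$,
\begin{equation}\label{eq:single}
\PP_X(h_w\ge s)\le(1+o(1))m^{1+\kappa_c}e^{\kappa_c\Ent(w)}\Big(1+\frac s{\mu r}\Big)^{-r}.
\end{equation}
The error in \eqref{eq:single} is uniform in $s$, and over families of weights obeying common bounds.
\end{lemma}
\begin{proof}
Consider a weight $w$ on $Y_c$ with mean $\mu$. Let $L$ range over the level sets of $w$ within its support, and put
\[\delta_L=\frac{|L|}{|Y_c|},\qquad\pi_L=\frac{\E\,w\one_L}{\mu},\qquad\Gamma=\sum_L\pi_L\delta_L^{-\kappa_c/r}.\]
Let $d(x,L)=|N_c(x)\cap L|/|L|$. Then
\[\sum_L\pi_L\big(d(x,L)-p_c\big)=g_c\Big(1+\frac{h_w(x)}{\mu r}\Big).\]
So if $h_w(x)\ge s$ and $\tau:=1+s/(\mu r)>0$, some $L$ satisfies
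\begin{equation}\label{eq:level}
d(x,L)-p_c\ge g_c\,\delta_L^{-\kappa_c/r}\tau/\Gamma.
\end{equation}

Apply this to both $w_R$ and $w_B$, and fix one of the at most $m^2$ pairs $(L_R,L_B)$. Let $X''$ be the set of $x\in X'$ satisfying \eqref{eq:level} for both members of the pair. If $X''\neq\emptyset$, then $(S_R\cup T_R,S_B\cup T_B,X'',L_R,L_B)$ is a configuration. When we compare its score with the maximum, the powers of $\delta_L$ cancel, leaving
\begin{equation}\label{eq:exact}
\frac{|X''|}{|X|}\le\prod_ce^{-A_c|T_c|}(\Gamma_c/\tau_c)^r.
\end{equation}

It remains to estimate $\Gamma^r$. We have $\pi_L=O(\delta_L)$. Also $\delta^{-\kappa_c/r}=1+(\kappa_c/r)\log(1/\delta)+O(r^{-2}\delta^{-1/2})$ uniformly for $\delta\in(0,1]$. Hence
\begin{align*}
r\log\Gamma\le r(\Gamma-1)&=\kappa_c\sum_L\pi_L\log\frac{\pi_L}{\delta_L}+\kappa_c\sum_L\pi_L\log\frac1{\pi_L}+o(1)\\
&\le\kappa_c\Ent(w)+\kappa_c\log m+o(1).
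\end{align*}
For fixed $s$ we have $\tau^r\to e^s$, so summing \eqref{eq:exact} over the pairs gives \eqref{eq:joint}. For \eqref{eq:single} take $X'=X$ and $T_R=T_B=\emptyset$. In the other color use the constant weight $1$ and the threshold $0$, for which $\Gamma=\tau=1$ and $h_1\ge0$ on all of $X$.
\end{proof}

\subsection{Extending the spines}
Put $D=(2/(p_Rp_B))^{1+\kappa_R+\kappa_B}$. By the hypothesis of Theorem~\ref{thm:book}, we can fix $\eta\in(0,1/4)$ so small that the numbers
\begin{equation}\label{eq:rho}
\rho_c=e^{\eta}\sigma_c^{1-4\eta}D^{4\eta}\qquad\text{satisfy}\qquad\lambda_R\rho_R+\lambda_B\rho_B<1.
\end{equation}
Let $\theta=1-3\eta$. Given disjoint $T_R,T_B\subseteq X$, define
\begin{align*}
w_R&=\prod_{x\in T_R}\Big(1+\frac{f_R(x,\cdot)}{d_R}\Big)\prod_{x\in T_B}\Big(1+\frac{\alpha f_R(x,\cdot)}{d_R}\Big),\\
w_B&=\prod_{x\in T_B}\Big(1+\frac{f_B(x,\cdot)}{d_B}\Big)\prod_{x\in T_R}\Big(1+\frac{\beta f_B(x,\cdot)}{d_B}\Big),
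\end{align*}
and write $h_c=h_{w_c}$. Every factor of $w_c$ lies in $[0,1/p_c]$, and $1+f_c(x,\cdot)/d_c=\one_{N_c(x)}/d_c$. So $w_c$ is supported on the common neighborhood of $T_c$ in color $c$. There its value depends only on the number of $c$-neighbors in the other set. Thus it has at most $|T_R|+|T_B|+1$ nonzero values.

For fixed integers $i,j\ge0$, a \emph{state of type $(i,j)$} is a choice of sets $T_R,T_B,X'\subseteq X$, for each $r$ in a subsequence, with the following properties.
\begin{enumerate}
\item[(a)] The sets $T_R,T_B$ are disjoint, of sizes $i,j$. Each $T_c$ is a clique of color $c$ joined to all of $X'$ in that color.
\item[(b)] The functions $w_R,w_B$ have mean $1+o(1)$, and
\[\Ent(w_R)\le i\log\frac1{p_R}+jI(p_R,\alpha)+o(1),\quad\Ent(w_B)\le j\log\frac1{p_B}+iI(p_B,\beta)+o(1).\]
\item[(c)] $|h_R|,|h_B|=O(1)$ uniformly on $X'$.
\item[(d)] $Z:=\E_X\big[\one_{X'}e^{\theta(h_R+h_B)}\big]\ge\frac12\rho_R^i\rho_B^j$.
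\end{enumerate}
There is a state of type $(0,0)$. Indeed, take $X'=\{x\in X:h_R,h_B\le2\}$. By \eqref{eq:single} this set has density at least $1-2e^{-2}-o(1)>1/2$, and here $h_R,h_B\ge0$.

\begin{lemma}\label{lem:step}
If there is a state of type $(i,j)$, then there is one of type $(i+1,j)$ or $(i,j+1)$.
\end{lemma}
\begin{proof}
Let $\nu$ be the probability measure on $X'$ proportional to $e^{\theta(h_R+h_B)}$. By (c) and (d), every atom of $\nu$ has mass $O(1/|X|)$. For $x,x'\in X'$ define
\[u(x,x')=\frac{\theta r}{g_Rd_R}\E_y\,w_R(y)f_R(x,y)f_R(x',y),\qquad v(x,x')=\frac{\theta r}{g_Bd_B}\E_y\,w_B(y)f_B(x,y)f_B(x',y).\]
For $x\in X'$ and $s\in[0,1]$, consider multiplying $w_R$ by $1+sf_R(x,\cdot)/d_R$. This adds exactly $su(x,x')$ to $\theta h_R(x')$. It changes the mean of $w_R$ by $sg_Rh_R(x)/(rd_R)=O(1/r)$, so the result is a weight, uniformly in $x$. The same holds for $w_B$ and $v$.

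\emph{Finding many good vertices.} Let $x,x'$ be independent with law $\nu$. By \eqref{eq:moments}, the mixed moments of $(u,v)$ are nonnegative. Taking $s=1$ above, we see that $u(x,\cdot)=\theta(h_w-h_R)$ for a weight $w$ depending on $x$. So \eqref{eq:single}, property (c) and the bound on the atoms of $\nu$ give the tail estimate required in Lemma~\ref{lem:limit}. The same applies to $v$.

Fix $\gamma$ with $\lambda_R\rho_R+\lambda_B\rho_B<\gamma<1$, and take $M$ and a subsequence from that lemma. Define
\begin{gather*}
X_c(x)=\{x'\in X'\cap N_c(x):|u(x,x')|,|v(x,x')|\le M\},\\
z_R(x)=\sum_{x'\in X_R(x)}\nu(x')e^{u+\beta v},\qquad z_B(x)=\sum_{x'\in X_B(x)}\nu(x')e^{\alpha u+v}.
\end{gather*}
Every pair $x\ne x'$ is red or blue, and $\PP(x=x')=O(1/|X|)=o(1)$. Hence \eqref{eq:cert} gives
\[\E_{x\sim\nu}\big[\lambda_Rz_R(x)+\lambda_Bz_B(x)\big]\ge\gamma-o(1).\]
As $z_c\le e^{2M}$, the vertices $x$ with $z_R(x)\ge\rho_R$ or $z_B(x)\ge\rho_B$ have $\nu$-measure bounded away from zero. Call them \emph{good}.

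\emph{Controlling the entropy.} The function $\tilde w_c=1+w_c\log w_c$ lies between $1/2$ and $O(1)$, so it becomes a weight after division by its mean. By \eqref{eq:single} with $s=\sqrt r$, we have $\E_y\tilde w_c(y)f_c(x,y)\le O(r^{-1/2})$ for all $x$ outside a set of $\nu$-measure $o(1)$. Since $\E_yf_c(x,y)\ge0$, we can choose a good $x$ such that
\[\E_y\big[w_c\log w_c\cdot f_c(x,y)\big]\le o(1)\qquad\text{for both }c.\]
Let $\varphi=1+sf_c(x,\cdot)/d_c$ with $s\in[0,1]$. By (b) and (c), $\E\,w_c\one_{N_c(x)}=d_c+o(1)$. Therefore
\begin{align*}
\Ent(w_c\varphi)&=\Ent(w_c)+\frac s{d_c}\E\big[w_c\log w_c\cdot f_c(x,\cdot)\big]+\E\,w_c\varphi\log\varphi\\
&\le\Ent(w_c)+I(d_c,s)+o(1)\le\Ent(w_c)+I(p_c,s)+o(1).
\end{align*}

\emph{The new state.} Along a subsequence there is a fixed color $c$ with $z_c(x)\ge\rho_c$. Add $x$ to $T_c$ and replace $X'$ by $X_c(x)$. Property (a) persists, and we have just checked (b). The pair $(\theta h_R,\theta h_B)$ changes by $(u,\beta v)$ if $c=R$, and by $(\alpha u,v)$ if $c=B$. So (c) persists, and $Z$ is multiplied by $z_c(x)$, which gives (d).
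\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:book}]
Fix a large integer $T$. By Lemma~\ref{lem:step} there is a state of type $(i,j)$ with $i+j=T$. For real $s,s'$ let
\[P(s,s')=\limsup_{r\to\infty}\PP_X(x\in X',\,h_R\ge s,\,h_B\ge s').\]
From \eqref{eq:joint} and (b) we get
\[P(s,s')\le Ke^{-s-s'},\qquad K=(T+1)^{2+\kappa_R+\kappa_B}\sigma_R^i\sigma_B^j.\]
From \eqref{eq:single}, (b) and $T+1\le2^T$ we get $P(s,s')\le D^Te^{-\max(s,s',0)}$. Take the geometric mean of these bounds with exponents $1-4\eta$ and $4\eta$. Since $s+s'-4\max(s,s',0)\le-|s|-|s'|$, this gives
\[e^{\theta(s+s')}P(s,s')\le K^{1-4\eta}D^{4\eta T}e^{-\eta(|s|+|s'|)}.\]
Now write $e^{\theta h}=\theta\int_{-\infty}^he^{\theta s}\,ds$ in the definition of $Z$. Property (c) supplies an integrable majorant, so the reverse Fatou lemma and \eqref{eq:rho} give
\[\limsup_{r\to\infty}Z\le\iint e^{\theta(s+s')}P(s,s')\,ds\,ds'\le4\eta^{-2}(T+1)^{2+\kappa_R+\kappa_B}e^{-\eta T}\rho_R^i\rho_B^j.\]
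For large $T$ this contradicts (d).
\end{proof}

\subsection{Near-optimality of the certificate}
Setting $v=0$ in \eqref{eq:cert} forces $c_1>0$ and
\[\lambda_R\ge\frac{e^{z-1}}z,\qquad\lambda_B\ge\frac{e^{\alpha z-1}}{\alpha z},\qquad\text{where }z=1/c_1.\]
For $\alpha=1/3$ the larger of these two bounds is least at $z=\frac32\log3$, where it exceeds $1.159$. So the constant in $\mathsf C_1$ is within half a percent of the best possible for a certificate with that tilt. We have not been able to prove $R(k,k)\le3^k$. We expect that this would need more information about $u$ and $v$ than \eqref{eq:moments}.

\section{Ramsey numbers}\label{sec:ramsey}
Call a pair $(a,b)$ of positive reals \emph{admissible} if $R(k,\ell)=O(e^{ak+b\ell})$ for all $k,\ell\ge1$. The set of admissible pairs is convex and closed under increasing a coordinate. It is also closed under the reflection $(a,b)^*=(b,a)$.

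\subsection{The structure of extremal colorings}
\begin{definition}\label{def:rule}
Let $\mathcal P$ be a finite set of pairs of positive reals, and let $(a,b)\in\mathcal P$. A \emph{rule} for $(a,b)$ consists of a certificate, numbers $\kappa_R,\kappa_B\ge0$, and pairs $(a_R,b_R),(a_B,b_B)\in\mathcal P$. With $W=1+\kappa_R+\kappa_B$, we require that
\begin{equation}\label{eq:budget}
A_R:=Wa-\kappa_Ba_B\ge\kappa_Ra_R,\qquad A_B:=Wb-\kappa_Rb_R\ge\kappa_Bb_B.
\end{equation}
Let $\Psi(p)=\lambda_R\sigma_R+\lambda_B\sigma_B$, where $\sigma_R,\sigma_B$ are given by \eqref{eq:sigma} with $p_R=p$ and $p_B=1-p$. The pair $(a,b)$ is \emph{covered} if every $p\in[1-e^{-b},e^{-a}]$ has $\Psi(p)<1$ for some rule.
\end{definition}

The next statement allows the members of $\mathcal P$ to rely on one another circularly.

\begin{proposition}\label{prop:closure}
If every member of $\mathcal P$ is covered or admissible, then every member of $\mathcal P$ is admissible.
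\end{proposition}
\begin{proof}
For a nonempty set $V$ of vertices in a coloring, let $\omega_c(V)$ be its clique number in color $c$. We must show that
\[\log|V|-a\,\omega_R(V)-b\,\omega_B(V)\]
is bounded above, over all colorings, all $V$ and all $(a,b)\in\mathcal P$. Given a coloring, choose $V$ and $(a,b)$ to maximize this expression, and call the maximum $\Delta$. Write $N=|V|$ and $\omega_c=\omega_c(V)$, and work inside $V$. All constants below depend only on $\mathcal P$. We may assume that $\Delta$ is large, so that $N$ is large. If $(a,b)$ is admissible then $\Delta=O(1)$, so we may also assume that $(a,b)$ is covered.

Passing to a red neighborhood lowers $\omega_R$. Hence maximality gives $|N_R(x)|\le e^{-a}N$ for all $x\in V$, and similarly $|N_B(x)|\le e^{-b}N$. Thus
\[1-e^{-b}-1/N\le|N_R(x)|/N\le e^{-a}.\]
For each $p\in[1-e^{-b},e^{-a}]$ choose a rule with $\Psi(p)<1$. By continuity, there is $\delta_p>0$ such that Theorem~\ref{thm:book} applies to this rule with $p_R=p-3\delta_p$ and $p_B=1-p-3\delta_p$. Finitely many of the intervals $(p-\delta_p,p+\delta_p)$ cover $[1-e^{-b},e^{-a}]$. As $N$ is large, one of them contains $|N_R(x)|/N$ for all $x$ in a set $X_0$ of size $\Omega(N)$. Use its parameters, and take $r=O(1)$ from Theorem~\ref{thm:book}.

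The configuration $(\emptyset,\emptyset,X_0,V,V)$ has $g_R,g_B\ge\delta_p$, so its $r$-score is $\Omega(N^W)$. A configuration of maximum score has $|X|<r$ and $g_c\le1$. Writing $i=|S_R|$ and $j=|S_B|$ for this configuration, we obtain
\[W\log N\le A_Ri+A_Bj+\kappa_R\log|Y_R|+\kappa_B\log|Y_B|+O(1).\]
The definition of $\Delta$ gives
\[\log|Y_R|\le a_R(\omega_R-i)+b_R\omega_B+\Delta,\qquad\log|Y_B|\le a_B\omega_R+b_B(\omega_B-j)+\Delta.\]
Substitute these bounds. By \eqref{eq:budget} the coefficients of $i$ and $j$ are then nonnegative, so we may replace $i$ by $\omega_R$ and $j$ by $\omega_B$. The result is
\[W\log N\le W(a\omega_R+b\omega_B)+(W-1)\Delta+O(1).\]
That is, $W\Delta\le(W-1)\Delta+O(1)$, and so $\Delta=O(1)$.
\end{proof}

\subsection{Closing the induction}
Define $P_i=(a_i,b_i)$ by
\begin{align*}
P_0&=(0.5737,\,0.5737),&P_1&=(0.69,\,0.482),&P_2&=(1.02,\,0.31),\\
P_3&=(1.2,\,0.251),&P_4&=(1.75,\,0.147),&P_5&=(2.12,\,0.096).
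\end{align*}

\begin{theorem}\label{thm:pairs}
The pairs $P_0,\dots,P_5$ are admissible.
\end{theorem}
\begin{proof}
Let $\mathcal P$ consist of the $P_i$ and their reflections. Each line of the following table is a rule. The last two columns are upper bounds for $\Psi$ at the left and right ends of the stated interval. When $\kappa_R=0$, the pair $(a_R,b_R)$ plays no role.
\begin{center}\footnotesize
\setlength{\tabcolsep}{4pt}
\begin{tabular}{clcccccllcc}
\toprule
$(a,b)$&interval&cert.&$\kappa_R$&$(a_R,b_R)$&$\kappa_B$&$(a_B,b_B)$&$A_R$&$A_B$&left&right\\
\midrule
$P_0$&$[0.5,0.564]$&$\mathsf C_1$&2.79&$P_2$&2.09&$P_3^*$&2.848766&2.508456&0.9969&0.9948\\
$P_1$&$[0.382,0.425]$&$\mathsf C_1$&1.24&$P_4$&1.66&$P_2^*$&2.1764&1.69752&0.9898&0.9950\\
$P_1$&$[0.425,0.502]$&$\mathsf C_1$&2.96&$P_3$&2.16&$P_2^*$&3.5532&2.20688&0.9871&0.9715\\
$P_2$&$[0.266,0.335]$&$\mathsf C_2$&2.08&$P_5$&2.86&$P_0$&4.418018&1.64172&0.9480&0.9929\\
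$P_2$&$[0.335,0.361]$&$\mathsf C_2$&2.91&$P_4$&2.06&$P_1^*$&5.09648&1.42293&0.9983&0.9989\\
$P_3$&$[0.221,0.27]$&$\mathsf C_2$&3.02&$P_5$&3.11&$P_1$&6.4101&1.49971&0.9957&0.9858\\
$P_3$&$[0.27,0.302]$&$\mathsf C_2$&2.72&$P_5$&2.08&$P_0$&5.766704&1.19468&0.9922&0.9983\\
$P_4$&$[0.136,0.174]$&$\mathsf C_0$&0&--&0.438&$P_1$&2.21428&0.211386&0.9795&0.9990\\
$P_5$&$[0.091,0.1201]$&$\mathsf C_0$&0&--&0.448&$P_2$&2.6128&0.139008&0.9848&0.9993\\
\bottomrule
\end{tabular}
\end{center}
The values of $A_R,A_B$ are exact, and \eqref{eq:budget} is immediate from them. The last two columns are direct evaluations of
\[\Psi(p)=\lambda_Rp^{-\kappa_R}e^{\kappa_BI(1-p,\beta)-A_R}+\lambda_B(1-p)^{-\kappa_B}e^{\kappa_RI(p,\alpha)-A_B}.\]
For example, in the first line $I(\frac12,\frac13)=0.05663\ldots$, and so
\[\Psi(0.5)=1.1635\,(0.45089\ldots+0.40585\ldots)<0.9969.\]

Both terms of $\Psi$ are log-convex in $p$, because $I$ is convex in its first argument. So $\Psi$ is convex, and $\Psi<1$ on the whole of each interval. For $1\le i\le5$, the intervals listed for $P_i$ cover $[1-e^{-b_i},e^{-a_i}]$. Exchanging the colors turns a rule for $(a,b)$ at $p$ into a rule for $(a,b)^*$ at $1-p$. Hence the reflections are covered too. So is $P_0$, since $e^{-0.5737}<0.564$. Proposition~\ref{prop:closure} now applies.
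\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Admissibility of $P_0$ gives $R(k,k)=O(e^{1.1474k})$. Finally, $\log3.15=1.147402\ldots>1.1474$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:off}]
Put
\[E(t)=(1+t)\log(1+t)-t\log t-t\log\tfrac54,\qquad\phi(t)=\min_{0\le i\le5}(a_it+b_i).\]
By Stirling's formula and compactness, it suffices to show that $\log R(k,\ell)\le kE(t)+o(k)$ whenever $\ell/k\to t\in[0,1]$. For $t=0$ this follows from \eqref{eq:ES}.

The breakpoints of $\phi$ are $t_i=(b_{i-1}-b_i)/(a_i-a_{i-1})$ for $1\le i\le5$. They are approximately $0.788$, $0.521$, $0.328$, $0.189$ and $0.138$. To four decimal places, the values of $E-\phi$ at $1,t_1,\dots,t_5$ are
\[0.0158,\quad0.0251,\quad0.0198,\quad0.0246,\quad0.0008,\quad0.0011.\]
Since $E$ is concave, $\phi\le E$ on $[t_5,1]$. Theorem~\ref{thm:pairs} therefore handles this range.

For smaller $t$, consider the pairs
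\[Q_y=(a,b)=\Big(\log\frac4{5(1-y)},\ \log\frac1y\Big).\]
We have $at+b\ge E(t)$ for all $t>0$, with equality when $y=1/(1+t)$. So it is enough to show that $Q_y$ is admissible for $0.729\le y<1$.

Suppose first that $0.729\le y\le0.9$. Then $a\in[a_{i-1},a_i]$ for some $i\in\{3,4,5\}$. The point $(a,b')$ on the segment $P_{i-1}P_i$ is admissible. It satisfies $at_i+b'=\phi(t_i)\le E(t_i)\le at_i+b$. Hence $b\ge b'$, and $Q_y$ is admissible.

Now let $y=1-\varepsilon>0.9$, and suppose that $Q_{y^3}$ is admissible. Use the rule with certificate $\mathsf C_0$, $\kappa_R=0$, $\kappa_B=1/2$ and $(a_B,b_B)=Q_{y^3}$. Then \eqref{eq:budget} holds. For $p\le e^{-a}=5\varepsilon/4$ we have
\[\Psi(p)=\frac{\frac54\varepsilon(1+y+y^2)^{-1/2}+y^{3/2}}{\sqrt{1-p}}\le\frac{0.76\varepsilon+1-1.46\varepsilon}{1-0.65\varepsilon}<1.\]
By Proposition~\ref{prop:closure}, $Q_y$ is admissible. Repeated cubing takes every $y\in(0.9,1)$ into $[0.729,0.9]$, so induction completes the proof.
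\end{proof}

\end{document}
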